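\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Sharp thresholds for exact recovery of sparsity\\ with Fourier and deterministic designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With a Gaussian design, $\ell_1$-minimization recovers an $s$-sparse vector in dimension $p$ once the number $n$ of observations passes the Donoho--Tanner threshold $p\,\psi(s/p)$. Experiments have long shown the same threshold for partial Fourier matrices, and even for matrices containing no randomness. We prove this universality. Our result applies to every real or complex tight frame whose correlations are of order $n^{-1/2}$ in a moment sense, and to signals with random support and signs. For any $\nu>0$, the probability of exact recovery tends to one if $n>(1+\nu)\,p\,\psi(s/p)$, and to zero if $n<(1-\nu)\,p\,\psi(s/p)$. The sample size may be anywhere between polylogarithmic and linear in $p$. The designs covered include random rows of Fourier, cosine and Hadamard matrices, spikes and sines, chirps, and equiangular tight frames. Above the threshold, recovery is stable under noise. The main new tool turns an approximate dual certificate into exact recovery without using any restricted isometry property.
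\end{abstract}

\section{Introduction}

How many linear observations are needed to identify a sparse vector by convex optimization? For designs with independent Gaussian rows, the answer is known down to the constant. The designs used in imaging, spectroscopy and radar are quite different. They consist of rows of a fast transform, or are given by an algebraic formula. It is common practice to predict their behavior from the Gaussian theory, and this paper justifies that practice for exact recovery.

To fix notation, let $\K$ be $\R$ or $\C$, and let $d\in\{1,2\}$ be its real dimension. We observe $y=A\beta^*$, where $A\in\K^{n\times p}$ and $\beta^*$ has $s$ non-zero entries, and solve the basis pursuit program
\begin{equation}\label{BP}
\min_{\beta\in\K^p}\|\beta\|_1\quad\text{subject to}\quad A\beta=y .
\end{equation}
With noisy observations we use the Lasso
\begin{equation}\label{Lasso}
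\min_{\beta\in\K^p}\Big\{\tfrac12\|y-A\beta\|_2^2+\lambda\|\beta\|_1\Big\}.
\end{equation}
Let $g$ be a standard Gaussian variable in $\K$, so that $\E|g|^2=1$, and define
\begin{equation}\label{psi}
\psi(\eps):=\inf_{\tau\ge0}\Big\{\eps(1+\tau^2)+(1-\eps)\,\E(|g|-\tau)_+^2\Big\},\qquad \eps\in[0,1].
\end{equation}
This function is concave, continuous and non-decreasing, with $\psi(0)=0$ and $\eps\le\psi(\eps)\le1$. The Gaussian tail bound gives
\begin{equation}\label{psismall}
\psi(\eps)=(1+o(1))\,\tfrac2d\,\eps\log(1/\eps)\qquad\text{as }\eps\to0 .
\end{equation}

\subsection{Overview of previous work}

For standard Gaussian designs, Wainwright~\cite{W} showed that the Lasso recovers the signs of $\beta^*$ with a sharp threshold at $n\approx2s\log(p-s)$. For deterministic designs, that paper gives sufficient conditions only. Basis pursuit with a real Gaussian design has the lower threshold $p\,\psi(s/p)$. This was found by Donoho and Tanner~\cite{D,DT}, and later explained by Gaussian comparison and conic geometry~\cite{Sto,ALMT}. The complex curve was derived by Maleki et al.~\cite{MAYB}. Bayati, Lelarge and Montanari~\cite{BLM} and Oymak and Tropp~\cite{OT} extended the real threshold to matrices with independent entries.

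Donoho and Tanner~\cite{DTobs} observed the same threshold for random rows of Fourier and Hadamard matrices, and asked for an explanation. Monajemi et al.~\cite{Mon} then observed it for many deterministic designs, among them spikes and sines, Paley frames and chirps. The exact recovery theorems that we know for such designs~\cite{CRT,CR,Tropp,CP} require $n\ge Cs\log p$, even for random signals. Their constants are not sharp, and for $s$ proportional to $p$ they give nothing. Restricted isometry arguments cannot close this gap. The kernel of the spikes-and-sines matrix may contain vectors with only $2\sqrt n$ non-zero entries~\cite{DH}, and even the recent explicit restricted isometries of K\"ummerle and Mixon~\cite{KM} have order $n^{2/3-o(1)}$.

The closest work is that of Dudeja, Lu and Sen~\cite{DLS}, Dudeja, Sen and Lu~\cite{DSL}, and Wang, Zhong and Fan~\cite{WZF}. For $n$ proportional to $p$ and nearly deterministic matrices, these papers prove universality of a fixed number of message passing steps, and of the risk of strongly convex regularized estimators. Such results describe averages over coordinates. They do not distinguish exact recovery from a failure confined to $o(p)$ coordinates, which is the kind of failure that sparse kernel vectors could produce.

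\subsection{Our contributions}

We prove that $p\,\psi(s/p)$ is the sharp threshold for exact recovery for every incoherent tight frame, real or complex. The design is a fixed matrix, and only the support and signs of the signal are random. One statement covers linear and sublinear sparsity. To our knowledge, this is the first proof of the universality observed in~\cite{DTobs,Mon} for exact recovery of signed and complex signals with these designs.

The proof has three parts.
\begin{enumerate}
\item We show that an approximate dual certificate suffices for exact recovery. The kernel of an incoherent frame may contain sparse vectors, but the set of such vectors has little metric entropy, and random signs avoid all of them at once.
\item For $n$ proportional to $p$, we construct one vector at the critical sparsity. Its component in the row space is an approximate certificate, and its component in the kernel gives the converse. This step uses a state evolution lemma of the kind proved in~\cite{DLS,DSL,WZF}.
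\item For $n=o(p)$, we write down the certificate and the obstruction explicitly.
\end{enumerate}

Section~\ref{SecPre} contains the first part. Section~\ref{SecMain} states the main theorem, derives some consequences and gives its proof. Section~\ref{SecDisc} describes what remains open. The lemmas are proved in the appendices.

\section{Some preliminary analysis}\label{SecPre}

We write $\ip ab:=\re\sum_i\bar a_ib_i$. A \emph{phase} is an element of $\K$ of modulus one, and $\sgn(x):=x/|x|$, with $\sgn(0)=0$. For a design $A$, put
\[
L:=p/n,\qquad B:=A^*A-I_p,\qquad \mu:=\max_{i,j}|B_{ij}| .
\]
Throughout, we consider a sequence of designs with $p\to\infty$ such that
\begin{subequations}\label{Cond}
\begin{align}
&AA^*=L\,I_n, \label{CondA}\\
&\max_j\|Be_j\|_q=O\big(p^{1/q}/\sqrt n\big)\ \text{ for each fixed }q\in[1,\infty),\qquad \mu\,(\log p)^2\to0, \label{CondB}\\
&n\ge(\log p)^{13},\qquad \limsup n/p<1. \label{CondC}
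\end{align}
\end{subequations}
Condition~\eqref{CondA} says that the columns form a tight frame, so that $P:=A^*A/L$ is the orthogonal projection onto $(\ker A)^\perp$. Condition~\eqref{CondB} says that the columns have nearly unit norm, and that their correlations are typically of order $n^{-1/2}$. Constants $C$ and $C_q$ may depend on the constants in~\eqref{CondB} and on fixed parameters, but never on $p$.

\subsection{Necessary and sufficient conditions}

A \emph{pattern} is a vector $z$ whose entries are zeros or phases. If $S$ is its support, we define
\[
f_z(v):=\|v_{S^c}\|_1-\ip zv .
\]
The following facts are standard; see Appendix~\ref{AppBasic}.

\begin{lemma}\label{LemBasic}
Let $\sgn(\beta^*)=z$.
\begin{enumerate}
\item[(a)] For all $v$, we have $\|\beta^*-v\|_1\ge\|\beta^*\|_1+f_z(v)$. Hence $\beta^*$ is the unique solution of~\eqref{BP} if $f_z>0$ on $\ker A\setminus\{0\}$.
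\item[(b)] If $f_z(v)<0$ for some $v\in\ker A$, then $\beta^*$ does not solve~\eqref{BP}.
\item[(c)] The function $f_z$ is $1$-Lipschitz in the $\ell_1$ norm. Setting entries of $z$ to zero can only increase it.
\end{enumerate}
\end{lemma}

A \emph{uniform $s$-pattern} has a uniformly random support of size $s$, with independent uniform phases on the support. A \emph{pattern of density $\eps$} has independent entries, each equal to zero with probability $1-\eps$ and to a uniform phase otherwise. The two can be coupled so that the one with smaller support is obtained from the other by deleting entries. By Lemma~\ref{LemBasic}(c), it is therefore enough to prove success at a density slightly above $s/p$, and failure at a density slightly below it.

\subsection{Recovery of sparsity: approximate certificates}

For $\zeta\in\K$, let $K(\zeta):=\{\zeta\}$ if $\zeta\ne0$, and let $K(0):=\{x\in\K:|x|\le1\}$. The usual dual certificate for $z$ is a vector $w\perp\ker A$ with $w_i\in K(z_i)$ for every $i$. We show that these constraints need only hold in mean square, provided that the target is slightly perturbed.

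Given $\eps\in(0,1)$ and $\gamma\in[0,1/2]$, define the \emph{$(\eps,\gamma)$-target} $\zeta\in\K^p$ by
\begin{equation}\label{target}
\zeta_i:=z'_i\,(1+8b_i\theta_i).
\end{equation}
Here $z'$ is a pattern of density $\eps$, the $b_i$ are Bernoulli variables with mean $2\gamma(1-\gamma)$, the $\theta_i$ are uniform phases, and all of these are independent. The vector $\zeta$ has the same support as $z'$. Its entries have a phase-invariant law, and satisfy $|\zeta_i|\le9$ and $\E|\zeta_i|^2=\eps m_\gamma$, where $m_\gamma:=1+128\gamma(1-\gamma)$.

\begin{proposition}\label{PropExact}
Let $\gamma\in(0,1/2]$, and let $\zeta$ be an $(\eps,\gamma)$-target. Let $w\perp\ker A$ be any random vector, possibly depending on $\zeta$, and put $\Delta_i:=\dist(w_i,K(\zeta_i))$. Let $z$ be a pattern of density $(1-\gamma)\eps$. Then for all $\eta\ge0$, $q\ge4$ and $R\ge C_qL^{1/q}$,
\begin{multline}\label{ExactBound}
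\tfrac\gamma2\;\Prob\Big[f_z(v)<\tfrac\gamma2\|v\|_1\ \text{for some }v\in\ker A\Big]\\
\le\ \eta+\E\min\Big\{9,\ \frac{R}{\sqrt n}\,\|(\Delta-\eta)_+\|_2\Big\}+\frac{C_qL^{2/q}}{R^{1/4}}+C\sqrt{\mu\log p}.
\end{multline}
\end{proposition}

When $L$ is bounded, the bound is small as soon as $R$ is a large constant and $\|\Delta\|_2\ll\sqrt p$. No control of individual coordinates of $w$ is needed.

\subsection{Proof of Proposition~\ref{PropExact}}

Let $V:=\{v\in\ker A:\|v\|_1\le1\}$. Let $N(t)$ be the largest size of a subset of $V$ whose pairwise Euclidean distances exceed $t$. The next lemma, proved in Appendix~\ref{AppEntropy}, is the only place in this proof where incoherence is used.

\begin{lemma}\label{LemEntropy}
Every $v\in V$ satisfies $\|v\|_2\le\sqrt\mu$. Moreover, for $q\ge4$ and $R\ge C_qL^{1/q}$,
\[
\log N(R/\sqrt n)\le C_q\,L^{4/q}\,n\,R^{-5/2}+\log(5ep).
\]
\end{lemma}

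For the whole $\ell_1$ ball, the entropy decays no faster than $nR^{-2}$. The better exponent makes the entropy integral below converge.

Let $S'$ be the support of $\zeta$, and define
\[
\Psi:=\sup_{v\in V}\big\{\ip\zeta v-\|v_{S'^c}\|_1\big\}.
\]
Let $\Psi_r$ be the same supremum restricted to $\|v\|_2\le r$, where $r:=R/\sqrt n$.

\paragraph{Reduction to $\Psi$:}
Generate $z$ from $z'$ by deleting each entry with probability $\gamma$, and let $D_i$ be the deletion indicators. For $i\in S'$, put $G_i(v):=|v_i|+\re(\bar z_i'v_i)$. Then $f_z=f_{z'}+\sum_{i\in S'}D_iG_i$ and $\sum_{i\in S'}G_i(v)=\|v\|_1-f_{z'}(v)$. Therefore
\[
\gamma\|v\|_1-f_z(v)=-(1-\gamma)f_{z'}(v)+\sum_{i\in S'}(\gamma-D_i)\,G_i(v).
\]
Take the supremum over $V$, and then the expectation. By Jensen's inequality, the result can only increase if each $\gamma-D_i$ is replaced by $D_i'-D_i$, where $D'$ is an independent copy of $D$. This difference has the law of $\xi_ib_i$, where $\xi_i$ is a uniform sign.

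We now use a contraction argument, as in Maurer~\cite{Mau}. Since $\E|\re(\bar\theta x)|\ge2|x|/\pi$ for a uniform phase $\theta$, we have
\[
G_i(v)-G_i(\tilde v)\le2|v_i-\tilde v_i|\le\E_{\theta_i}|\ell_i(v)-\ell_i(\tilde v)|,
\qquad \ell_i(v):=8(1-\gamma)\re(\overline{z_i'\theta_i}\,v_i).
\]
Hence, for any bounded function $H$ on $V$,
\begin{align*}
\E_{\xi_i}\sup_v\{\xi_iG_i(v)+H(v)\}
&=\tfrac12\sup_{v,\tilde v}\{G_i(v)-G_i(\tilde v)+H(v)+H(\tilde v)\}\\
&\le\tfrac12\E_{\theta_i}\sup_{v,\tilde v}\{|\ell_i(v)-\ell_i(\tilde v)|+H(v)+H(\tilde v)\}\\
&=\E_{\theta_i}\sup_v\{\ell_i(v)+H(v)\}.
\end{align*}
Applying this to one coordinate at a time, and recalling~\eqref{target}, we obtain
\[
\E\sup_{v\in V}\{\gamma\|v\|_1-f_z(v)\}\le(1-\gamma)\,\E\Psi .
\]
The supremum on the left is non-negative, and it exceeds $\gamma/2$ on the event in~\eqref{ExactBound}. By Markov's inequality, the left side of~\eqref{ExactBound} is at most $\E\Psi$.

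\paragraph{Reduction to $\Psi_r$:}
Condition on $S'$. Let $v^1,\dots,v^{N(r)}$ be a largest $r$-separated subset of $V$. The cells $V_k:=\{v\in V:\|v-v^k\|_2\le r\}$ cover $V$, so that
\[
\Psi\le\max_kY_k+\max_k\ip\zeta{v^k},\qquad
Y_k(\zeta):=\sup_{v\in V_k}\big\{\ip\zeta{v-v^k}-\|v_{S'^c}\|_1\big\}.
\]
If $v,\tilde v\in V_k$, then $u=(v-\tilde v)/2$ lies in $V$, and satisfies $\|u\|_2\le r$ and $2\|u_{S'^c}\|_1\le\|v_{S'^c}\|_1+\|\tilde v_{S'^c}\|_1$. Thus $Y_k(\zeta)+Y_k(-\zeta)\le2\Psi_r$. Since $\zeta$ is symmetric, it follows that $\E Y_k\le\E\Psi_r$ for every $k$.

Let $v$ attain the supremum in $Y_k$. Changing $\zeta_i$ lowers $Y_k$ by at most $18|v_i-v_i^k|$, and the squares of these amounts sum to at most $324r^2$. By~\cite[Theorem~6.7]{BLMbook}, this implies $\Prob[Y_k>\E Y_k+t]\le\exp(-t^2/(648r^2))$. Hence $\E\max_k(Y_k-\E Y_k)\le Cr\sqrt{\log N(r)}$. We bound $\E\max_k\ip\zeta{v^k}$ by Dudley's entropy integral, and then apply Lemma~\ref{LemEntropy}. This gives
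\[
\E\Psi-\E\Psi_r\le C\Big(r\sqrt{\log N(r)}+\int_r^\infty\sqrt{\log N(t)}\,dt\Big)
\le\frac{C_qL^{2/q}}{R^{1/4}}+C\sqrt{\mu\log p},
\]
where we used that $N(t)=1$ for $t\ge2\sqrt\mu$.

\paragraph{Analysis of $\Psi_r$:}
Every $v\in V$ is orthogonal to $w$. Therefore
\[
\ip\zeta v-\|v_{S'^c}\|_1=\ip{\zeta-w}v-\|v_{S'^c}\|_1\le\sum_i\Delta_i|v_i|\le\eta+\|(\Delta-\eta)_+\|_2\,\|v\|_2 .
\]
Since also $\Psi_r\le9$, the proposition follows. \qed

\section{Recovery of sparsity: incoherent tight frames}\label{SecMain}

\subsection{Statement of main result}

\begin{theorem}\label{ThmMain}
Consider a sequence of real or complex designs satisfying~\eqref{Cond}, and let $z$ be a uniform $s$-pattern. For each fixed $\nu\in(0,1)$, the following statements hold with probability tending to one.
\begin{enumerate}
\item[(a)] If $n<(1-\nu)\,p\,\psi(s/p)$, then no $\beta^*$ with $\sgn(\beta^*)=z$ solves~\eqref{BP}.
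\item[(b)] If $n>(1+\nu)\,p\,\psi(s/p)$, then every $\beta^*$ with $\sgn(\beta^*)=z$ is the unique solution of~\eqref{BP}. In fact,
\begin{equation}\label{Robust}
f_z(v)\ge\frac\nu{2000}\,\|v\|_1\qquad\text{for all }v\in\ker A .
\end{equation}
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark:} The magnitudes of the entries of $\beta^*$ are arbitrary, and may depend on $z$. Equivalently, the theorem applies to any fixed $s$-sparse signal, once the columns of $A$ have been randomly permuted and multiplied by random phases. Some randomness is necessary, because $\ker A$ may contain vectors with $O(\sqrt n)$ non-zero entries.

\subsection{Some consequences}

\subsubsection{Deterministic frames}

If $\mu=O(n^{-1/2})$, then~\eqref{CondB} follows from~\eqref{CondC}.

\begin{corollary}
Under the scaling~\eqref{CondC}, Theorem~\ref{ThmMain} holds for all unit-norm tight frames with coherence $O(n^{-1/2})$.
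\end{corollary}

This class contains every equiangular tight frame, such as the Paley frames. It also contains every union of orthonormal bases with mutual coherence $O(n^{-1/2})$, such as spikes and sines, linear chirps of prime length, and Kerdock frames. For instance, let $A=[\,I\ \ H\,]$, where $H$ is any normalized real Hadamard matrix. Solving $\psi(\eps)=1/2$ shows that the threshold for real signals is at $s\approx0.386\,n$. The results of~\cite{CR,Tropp,CP} require $s=O(n/\log n)$.

\subsubsection{Partial Fourier ensembles}

\begin{corollary}\label{CorFourier}
Let $U$ be an orthogonal or unitary $p\times p$ matrix with entries $O(p^{-1/2})$, such as the Fourier, cosine or Hadamard matrix. Let $A$ consist of $n$ distinct random rows of $\sqrt{p/n}\,U$, chosen independently of $z$. Under the scaling~\eqref{CondC}, Theorem~\ref{ThmMain} holds for $A$.
\end{corollary}

We verify the hypotheses in Appendix~\ref{AppFourier}. In particular, let $(\log p)^{13}\le s=o(p)$. By~\eqref{psismall}, basis pursuit then needs $(1+o(1))\,s\log(p/s)$ Fourier coefficients for a complex signal, and $(2+o(1))\,s\log(p/s)$ Hadamard coefficients for a real one.

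\subsubsection{Noisy observations}

Now let $y=A\beta^*+\omega$ with $\|\omega\|_2\le\sigma$. In the normalization of~\cite{W}, the design is $\sqrt n\,A$, and $\sigma>0$ bounds the root mean square noise per observation.

\begin{corollary}
The following statements hold with probability tending to one, simultaneously for all $\omega$ and all $\beta^*$ with $\sgn(\beta^*)=z$.
\begin{enumerate}
\item[(a)] In case (a) of Theorem~\ref{ThmMain}, no solution of~\eqref{Lasso} has sign pattern $z$, for any $\lambda>0$.
\item[(b)] In case (b), every solution $\hat\beta$ of~\eqref{Lasso} with $\lambda=\sigma/\sqrt n$ satisfies
\[
\|\hat\beta-\beta^*\|_1\le\frac{C\sigma\sqrt n}{\nu},\qquad
\|\hat\beta-\beta^*\|_\infty\le\frac{C\sigma(1+\mu\sqrt n)}{\nu},
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{corollary}

\begin{proof}
A Lasso solution has the least $\ell_1$ norm among all vectors with the same fitted values, which gives (a). For (b), put $v=\beta^*-\hat\beta$ and $c=\nu/2000$. We have $\|Pv\|_1\le\sqrt p\,\|Pv\|_2=\sqrt n\,\|Av\|_2$. Applying~\eqref{Robust} to $v-Pv$ therefore gives $f_z(v)\ge c\|v\|_1-2\sqrt n\|Av\|_2$. Optimality of $\hat\beta$ and Lemma~\ref{LemBasic}(a) now yield
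\[
\tfrac12\|Av\|_2^2+\lambda c\|v\|_1\le3\sigma\|Av\|_2 .
\]
Hence $\|Av\|_2\le6\sigma$ and $\lambda c\|v\|_1\le9\sigma^2/2$. The last claim follows from $v=A^*Av-Bv$.
\end{proof}

Thus, if $\mu=O(n^{-1/2})$ and the non-zero entries of $\beta^*$ exceed a large constant times $\sigma/\nu$ in modulus, thresholding the Lasso solution recovers the support exactly. This holds all the way down to the noiseless threshold, including for $s$ proportional to $p$.

\subsection{Proof of Theorem~\ref{ThmMain}(b)}

By passing to subsequences, we may assume in both parts of the theorem that $n/p\to\delta\in[0,1)$ and $s/p\to\eps_\infty$.

\subsubsection{A preliminary result}

Define
\begin{equation}\label{psigamma}
\psi_\gamma(\eps):=\inf_{\tau\ge0}\big\{\eps(1+m_\gamma\tau^2)+(1-\eps)\E(|g|-\tau)_+^2\big\}.
\end{equation}
This function is continuous, with $\psi_0=\psi$, $\psi_\gamma\le m_\gamma\psi$ and $\psi_\gamma(1)=1$. For $\eps\in(0,1)$, the infimum is attained at some $\tau>0$, which satisfies
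\begin{equation}\label{FOC}
\eps m_\gamma\tau=(1-\eps)\,\E(|g|-\tau)_+ .
\end{equation}
Let $F(h,\zeta)$ be the point of $\tau K(\zeta)$ nearest to $h$. We apply such functions to vectors coordinate by coordinate. A \emph{test function} is a function of polynomial growth that is unchanged when all its arguments are multiplied by the same phase, and that is continuous when $\zeta$ is restricted to the support of its law. The next lemma is proved in Appendix~\ref{AppCritical}.

\begin{lemma}\label{LemCritical}
Suppose that $\delta>0$. Fix $\eps\in(0,1)$ and $\gamma\in[0,1/2]$ with $\psi_\gamma(\eps)=\delta$, and let $\zeta$ be an $(\eps,\gamma)$-target. For every $\eta'>0$, there are random vectors $h\in\K^p$ with the following properties.
\begin{enumerate}
\item[(i)] With probability tending to one, $\|Ph-F(h,\zeta)\|_2\le\eta'\sqrt p$.
\item[(ii)] For each test function $Q$, we have $p^{-1}\sum_iQ(h_i,\zeta_i)\to\E Q(g,\zeta_1)$ in probability, where $g$ is independent of $\zeta_1$.
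\end{enumerate}
\end{lemma}

\subsubsection{Main argument}

We apply Proposition~\ref{PropExact} with $\gamma=\nu/1000$, so that $m_\gamma\le1+0.128\nu$.

\paragraph{Linear scaling ($\delta>0$):}
We have $\eps_\infty\le\psi(\eps_\infty)\le\delta/(1+\nu)$. By concavity of $\psi$,
\[
\psi_\gamma\Big(\frac{\eps_\infty}{1-\gamma}\Big)\le\frac{m_\gamma}{1-\gamma}\,\psi(\eps_\infty)<\delta<1=\psi_\gamma(1).
\]
So there is an $\eps<1$ with $(1-\gamma)\eps>\eps_\infty$ and $\psi_\gamma(\eps)=\delta$. Take $h$ from Lemma~\ref{LemCritical}, and set $w=Ph/\tau$. Then $\|\Delta\|_2\le\eta'\sqrt p/\tau$ with probability tending to one. With $\eta=0$ and $q=4$, the right side of~\eqref{ExactBound} has limit superior at most $R\eta'/(\tau\sqrt\delta)+CR^{-1/4}$. Let $\eta'\to0$, and then $R\to\infty$. This proves~\eqref{Robust} for patterns of density $(1-\gamma)\eps$, and hence for uniform $s$-patterns.

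\paragraph{Sublinear scaling ($\delta=0$):}
Here $L\to\infty$. Put $s_*:=dn/(2\log L)$, which tends to infinity. By~\eqref{psismall},
\begin{equation}\label{sstar}
p\,\psi(as_*/p)=(a+o(1))\,n\qquad\text{for each fixed }a>0 .
\end{equation}
Thus $s\le s_*/(1+0.9\nu)$ eventually. Define $\eps$ by $\eps p=s_*/(1+\nu/2)$. A pattern of density $(1-\gamma)\eps$ then has at least $s$ non-zero entries, with probability tending to one.

We use the certificate $w=A^*A\zeta=\zeta+B\zeta$. Condition~\eqref{CondA} gives
\begin{equation}\label{Bsquare}
B^2=(L-2)B+(L-1)I,\qquad\text{so that}\qquad \sum_j|B_{ij}|^2=(1+o(1))L
\end{equation}
uniformly in $i$. The sum $X_i:=\sum_{j\ne i}B_{ij}\zeta_j$ is independent of $\zeta_i$. Its terms are independent, symmetric and bounded by $9\mu$. For any phase $\theta$ and large $p$,
\[
\E\big(\re\bar\theta X_i\big)^2\le(1+o(1))\,\frac{\eps m_\gamma L}{d}\le\frac1{2(1+\nu/4)\log L}.
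\]
Also, $|X_i|\le(1+\nu/100)\max_\theta\re\bar\theta X_i$, where $\theta$ ranges over a fixed finite set of phases. Since $\mu\log L\to0$, Bernstein's bound on the moment generating function gives
\[
\E e^{\Lambda|X_i|}\le C\exp\Big(\frac{\Lambda^2}{4(1+\nu/5)\log L}\Big)\qquad\text{for }0\le\Lambda\le3\log L .
\]
For fixed $t\in(0,1]$, take $\Lambda=2(1+\nu/5)\,t\log L$. Since $x_+^2\le e^{\Lambda x}$ when $\Lambda\ge2$, we obtain $\E(|X_i|-t)_+^2\le CL^{-(1+\nu/5)t^2}$.

Fix $\eta\in(0,1)$. If $\zeta_i=0$, then $\Delta_i=(|X_i|-1)_+$. Otherwise $\Delta_i\le|X_i|+9\mu\le|X_i|+\eta/2$. As $\eps p\le n$, it follows that
\[
\E\|(\Delta-\eta)_+\|_2^2\le C\big(\eps p\,L^{-\eta^2/4}+p\,L^{-1-\nu/5}\big)\le Cn\,L^{-c},
\qquad c:=\min\{\eta^2/4,\ \nu/5\}.
\]
Choose $R=L^{c/4}$ and $q=64/c$. The right side of~\eqref{ExactBound} is then at most $\eta+CL^{-c/4}+CL^{-c/32}+o(1)$. Since $\eta$ is arbitrary, the proof is complete. \qed

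\subsection{Proof of Theorem~\ref{ThmMain}(a)}

By Lemma~\ref{LemBasic}, it suffices to find $v\in\ker A$ with $f_z(v)<0$, for a pattern $z$ of density smaller than $s/p$ by a constant factor.

\paragraph{Linear scaling ($\delta>0$):}
Since $\psi(\eps_\infty)>\delta$, there is an $\eps\in(0,\eps_\infty)$ with $\psi(\eps)=\delta$. Apply Lemma~\ref{LemCritical} with $\gamma=0$, so that $\zeta$ is a pattern of density $\eps$. Put $v^\circ:=F(h,\zeta)-h$. By property (ii) and~\eqref{FOC},
\[
p^{-1}f_\zeta(v^\circ)\to(1-\eps)\,\E(|g|-\tau)_+-\eps\tau=0
\]
in probability. Fix $\kappa>0$ with $\eps+\kappa<\eps_\infty$. Form $z$ from $\zeta$ by replacing each zero entry, independently with probability $\kappa$, by a fresh uniform phase. A replacement at coordinate $i$ lowers the value at $v^\circ$ by $|v_i^\circ|+\re(\bar z_iv_i^\circ)$. Since $\|v^\circ\|_2^2/p$ is bounded in probability, Chebyshev's inequality and~\eqref{FOC} give $p^{-1}f_z(v^\circ)\to-\kappa\eps\tau$.

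The vector $v:=Ph-h$ lies in $\ker A$, and property (i) gives $\|v-v^\circ\|_1\le\eta'p$. If we choose $\eta'<\kappa\eps\tau$, then $f_z(v)<0$ with probability tending to one.

\paragraph{Sublinear scaling ($\delta=0$):}
By~\eqref{sstar}, we have $s\ge(1+\nu)s_*$ eventually. Let $z$ have density $\eps$, where $\eps p=\bar s:=(1+\nu/2)s_*$. We will write $Az$ as a combination of the columns that correlate most strongly with it, at a smaller $\ell_1$ cost. Set
\[
\kappa^2:=\frac{\bar s}n,\qquad \Lambda^2:=\frac{2\log L}{1+\nu/4},\qquad a:=\frac8\nu .
\]
These choices ensure that, for some constant $c>0$,
\begin{equation}\label{Choices}
\frac{\kappa^2\Lambda^2}d=\frac{1+\nu/2}{1+\nu/4}>1,\qquad e^{\Lambda^2(1+1/a)/2}=L^{1-c}.
\end{equation}
By~\eqref{Bsquare}, we have $\kappa_i^2:=\E|(Bz)_i|^2=(1+o(1))\kappa^2$ uniformly in $i$. For each phase $\theta$, the real variable $X_{i\theta}:=\sqrt d\,\re\big(\bar\theta(Bz)_i\big)/\kappa_i$ has unit variance. Define
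\[
\varphi(t):=\frac{\sqrt{1+a}}{\Lambda}\exp\Big(\Lambda t-\frac{\Lambda^2}2-\frac a2(t-\Lambda)^2\Big),
\qquad \chi(t):=\varphi(t)-t-\frac1\Lambda .
\]
For a standard real Gaussian $Z$, a change of measure shows that $\E\varphi(Z)=1/\Lambda$ and $\E Z\varphi(Z)=1$. Hence $\E\chi(Z)=\E Z\chi(Z)=0$. These two cancellations lead to the following lemma, proved in Appendix~\ref{AppPair}.

\begin{lemma}\label{LemPair}
Uniformly in the phases $\theta,\theta'$ and in $i\ne j$,
\[
\E\chi(X_{i\theta})^2\le CL^{1-c},\qquad
\big|\E\,\chi(X_{i\theta})\chi(X_{j\theta'})\big|\le C(\log p)^4\big(|B_{ij}|^2+1/\bar s\big).
\]
\end{lemma}

Let $\E_\theta$ denote the average over a uniform phase, and put $x_i:=\kappa_i\sqrt d\;\E_\theta[\theta\,\varphi(X_{i\theta})]$. We have $\E_\theta\theta=0$ and $\E_\theta[\theta\re(\bar\theta u)]=u/d$ for $u\in\K$. Therefore
\[
x=Bz+r,\qquad r_i:=\kappa_i\sqrt d\;\E_\theta[\theta\,\chi(X_{i\theta})],\qquad
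|x_i|\le\kappa_i\sqrt d\,\Big(\frac1\Lambda+\E_\theta\chi(X_{i\theta})\Big).
\]
By Lemma~\ref{LemPair} and~\eqref{Cond}, the mean square of $p^{-1}\sum_i(\kappa_i/\kappa)\E_\theta\chi(X_{i\theta})$ is $O((\log p)^4/\bar s)=o(\Lambda^{-2})$. So $\|x\|_1\le(1+o(1))\,p\kappa\sqrt d/\Lambda$ in probability. In the same way,
\[
\E\|Ar\|_2^2=\sum_{i,j}(I+B)_{ij}\,\E\bar r_ir_j\le C\kappa^2\Big(pL^{1-c}+\frac{p^2(\log p)^4}{\bar s\sqrt n}\Big).
\]
Since $\|Pr\|_1\le\sqrt n\|Ar\|_2$, we deduce from~\eqref{CondC} that
\[
\frac{\E\|Pr\|_1^2}{(L\bar s)^2}\le C\Big(L^{-c}\log L+\frac{(\log p)^6}{\sqrt n}\Big)\to0 .
\]
Finally, let $\tilde z:=(x-Pr)/(L-1)$. Since $AP=A$ and $AB=(L-1)A$, we have $A\tilde z=Az$. The two estimates above give
\[
\|\tilde z\|_1\le\Big(\frac{\sqrt d}{\kappa\Lambda}+o(1)\Big)\bar s
\]
in probability, whereas $\|z\|_1/\bar s\to1$. By~\eqref{Choices}, the kernel vector $v=z-\tilde z$ satisfies $f_z(v)\le\|\tilde z\|_1-\|z\|_1<0$ with probability tending to one. \qed

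\section{Discussion}\label{SecDisc}

For a signal in random position, the threshold for exact $\ell_1$ recovery does not depend on any randomness in the design. Tightness and correlations of order $n^{-1/2}$ already force the Gaussian answer.

Several questions remain. Our proof uses symmetric phases, so it does not cover the non-negative signals that were also studied in~\cite{DTobs,Mon}. It gives no rate for the width of the transition. It does not locate the threshold for sign recovery by the Lasso without thresholding, which for Gaussian designs is higher~\cite{W}. Finally, it would be interesting to know whether~\eqref{CondB} can be weakened to coherence $1/\mathrm{polylog}(p)$, as in the non-sharp results of~\cite{CP}.

\appendix

\section{Proof of Lemma~\ref{LemBasic}}\label{AppBasic}

The function $t\mapsto\|\beta^*-tv\|_1$ is convex, and its right derivative at zero is $f_z(v)$. This gives (a) and (b). For (c), each coordinate contributes a $1$-Lipschitz function of $v_i$, and deleting $z_i$ adds $|v_i|+\re(\bar z_iv_i)\ge0$. \qed

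\section{Proof of Lemma~\ref{LemEntropy}}\label{AppEntropy}

Each $v\in V$ satisfies $v=-Bv$. Hence $\|v\|_\infty\le\mu$, and $\|v\|_2^2\le\|v\|_\infty\|v\|_1\le\mu$.

For the entropy bound, we apply Maurey's empirical method~\cite{Carl} to the operator $B$. Any $v\in V$ is the mean of a random vector with values in $\{0\}\cup\{2\theta e_j\}$, where $1\le j\le p$ and $\theta\in\{\pm1,\pm\sqrt{-1}\}\cap\K$. Let $\hat v$ be the average of $k\le n$ independent copies of this vector. Since $\ell_q$ has type 2 with constant $O(\sqrt q)$, condition~\eqref{CondB} gives
\[
\E\|v+B\hat v\|_q=\E\|B(\hat v-v)\|_q\le C_q\,p^{1/q}(nk)^{-1/2}.
\]
There are at most $\binom{4p+k}k\le(5ep/k)^k$ possible values of $\hat v$. So $V$ can be divided into that many parts, each of $\ell_q$ diameter at most $C_qp^{1/q}(nk)^{-1/2}$ and of $\ell_1$ diameter at most $2$.

Let $\vartheta:=q/(2q-2)\le2/3$. The inequality $\|u\|_2\le\|u\|_1^{1-\vartheta}\|u\|_q^\vartheta$ shows that each part has Euclidean diameter at most
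\[
C_q'\,n^{-1/2}L^{\vartheta/q}(n/k)^{\vartheta/2}\le C_q'\,n^{-1/2}L^{1/q}(n/k)^{1/3},
\]
where $C_q'\ge1$. Let $R\ge C_q'L^{1/q}$, and take $k=\lceil k_0\rceil$ with $k_0:=n(C_q'L^{1/q}/R)^3$. The diameter is then at most $R/\sqrt n$. Since $p/k_0\le LR^3$, we get
\[
\log N(R/\sqrt n)\le k_0\log(5eLR^3)+\log(5ep).
\]
The claim follows from $\log(5eLR^3)\le C_qL^{1/q}R^{1/2}$. \qed

\section{Proof of Lemma~\ref{LemCritical}}\label{AppCritical}

Put $\delta_p:=n/p$ and $M:=(P-\delta_pI)/\sqrt{\delta_p(1-\delta_p)}$. Then $M$ is Hermitian with trace zero, and
\begin{equation}\label{Mprops}
M^2=I+c_pM,\qquad c_p:=\frac{1-2\delta_p}{\sqrt{\delta_p(1-\delta_p)}},\qquad \max_{i,j}|M_{ij}|\le p^{-1/2+o(1)}.
\end{equation}
The last bound follows from~\eqref{CondB}, since $q$ is arbitrary. Complex Gaussian vectors below are always circularly symmetric.

\subsection{State evolution}

The iteration in the next lemma is orthogonal, or vector, approximate message passing~\cite{MP,RSF}. In the real case, its universality was established in~\cite{DLS,DSL,WZF}. We include a proof that covers both fields. It combines the conditioning argument of~\cite{Bol,RSF} with a graph expansion, as in~\cite{WZF}.

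\begin{lemma}\label{LemSE}
Let $u(h,\zeta)$ be a polynomial in its arguments and their conjugates, with $u(\theta h,\theta\zeta)=\theta u(h,\zeta)$ for all phases $\theta$. Suppose that $u(g,\zeta_1)$ has second moment one, is uncorrelated with $g$, and is not a function of $\zeta_1$ alone. Let $h^0$ be a standard Gaussian vector independent of $\zeta$, and define
\[
u^t:=u(h^t,\zeta),\qquad h^{t+1}:=Mu^t .
\]
Then for each $T$ and each test function $Q$,
\[
p^{-1}\sum_iQ(h_i^0,\dots,h_i^T,\zeta_i)\to\E Q(H^0,\dots,H^T,\zeta_1)\quad\text{in probability}.
\]
Here the $H^t$ are jointly Gaussian, standard and independent of $\zeta_1$. The variable $H^0$ is independent of the others, and $\E H^{a+1}\overline{H^{b+1}}=\E U^a\overline{U^b}$, where $U^t:=u(H^t,\zeta_1)$.
\end{lemma}

\begin{proof}
The limit law is determined by its moments. After averaging the empirical law over a common phase, it therefore suffices to treat real-valued invariant polynomials $Q$. Let $Y$ denote the empirical average of such a polynomial.

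\emph{Step 1: a uniformly random projection.} Suppose first that $P$ is a uniformly random projection of rank $n$, independent of $(h^0,\zeta)$. We prove convergence for all polynomials, by induction on time. Assume that it holds up to time $t$, and that $H^0,\dots,H^t$ are linearly independent.

Then $U^0,\dots,U^t$ are linearly independent, because each $U^a$ depends non-trivially on $H^a$ given $\zeta_1$ and the earlier variables. Regressing $H^b$ on $H^a$ shows that $\E U^a\overline{H^b}=0$ for all $a,b\le t$. Let $W$ be the span of $u^0,\dots,u^{t-1}$ and $h^1,\dots,h^t$, and write
\[
u^t=\sum_{a<t}\alpha_au^a+\sum_{a<t}\alpha_a'h^{a+1}+u^\perp,\qquad u^\perp\perp W .
\]
By the induction hypothesis, $\alpha_a'\to0$, and the $\alpha_a$ converge to the regression coefficients of $U^t$ on $U^0,\dots,U^{t-1}$. Also, $\|u^\perp\|_2^2/p$ converges to the residual variance $\varsigma^2>0$.

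By~\eqref{Mprops}, the space $W$ is invariant under $M$. Conditionally on the past, the restriction of $P$ to $W^\perp$ is a uniformly random projection of rank $n-O(1)$. So $Mu^\perp$ is $o(1)\,u^\perp$ plus a uniformly oriented vector orthogonal to $W$ and $u^\perp$. By~\eqref{Mprops}, this vector has norm $(1+o(1))\|u^\perp\|_2$. We generate its direction by projecting a fresh standard Gaussian vector $g'$, and obtain
\[
h^{t+1}=\sum_{a<t}\alpha_ah^{a+1}+\varsigma g'+\text{error}.
\]
The error is a combination of $g'$, the $u^a$ and the $h^a$, with coefficients tending to zero in probability. These vectors have bounded empirical moments of all orders. The law of large numbers in $g'$ now completes the induction.

\emph{Step 2: graph sums.} Call a directed multigraph \emph{balanced} if all its degrees are even (real case), or if in-degree equals out-degree at every vertex (complex case). For a connected balanced graph $\Gamma$, put
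\[
t_\Gamma:=p^{-1}\sum_{x}\ \prod_{(a\to b)\in\Gamma}M_{x_ax_b},
\]
where $x$ runs over all labelings of the vertices by $\{1,\dots,p\}$. We claim that, under~\eqref{Mprops}, $t_\Gamma$ has a limit depending only on $\Gamma$ and $\delta$.

We use induction on the number $k$ of vertices. If $k=1$, the limit is $1$ when there are no loops, and $0$ otherwise. Let $k\ge2$. If some vertex has degree two, summing over its label replaces its two edges by an entry of $M^2=I+c_pM$. This expresses $t_\Gamma$ through two connected balanced graphs with fewer vertices. Otherwise all degrees are at least four. There are then at least $2k$ edges, and $|t_\Gamma|\le p^{k-1}p^{-k+o(1)}\to0$. This proves the claim.

\emph{Step 3: comparison.} Unrolling the recursion writes $Y$ as a fixed linear combination of sums
\[
p^{-1}\sum_x\prod_{a\to b}M_{x_ax_b}\prod_aQ_a(h^0_{x_a},\zeta_{x_a})
\]
over labelings of rooted trees, where the $Q_a$ are monomials. Here conjugation reverses an edge, since $\overline{M_{ij}}=M_{ji}$. Define the \emph{charge} of a monomial as its degree in the variables minus its degree in their conjugates; in the real case, take its degree modulo two. By equivariance of $u$ and invariance of $Q$, the charge of $Q_a$ is the in-degree minus the out-degree of $a$.

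Now expand $\E Y^m$, and group the labelings by the partition of the vertices that they induce. The pairs $(h_i^0,\zeta_i)$ are independent, with a common phase-invariant law. So a partition contributes only if each of its blocks has total charge zero, and then the quotient graph is balanced. M\"obius inversion expresses the sum over injective labelings of this quotient through unrestricted sums over further quotients. These are balanced and have at most $m$ components. By Step 2, $\E Y^m$ has a limit that is the same for all sequences $M$ satisfying~\eqref{Mprops}.

A uniformly random projection satisfies $\max|M_{ij}|\le C\sqrt{(\log p)/p}$ with probability tending to one. Conditionally on this event, all moments of $Y$ stay bounded, and $Y\to\E Q$ in probability by Step 1. The common limit of $\E Y^m$ is therefore $(\E Q)^m$. Taking $m=1,2$ proves the lemma for our matrix $M$.
\end{proof}

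\subsection{The critical fixed point}

Write $F=F(g,\zeta_1)$. The function minimized in~\eqref{psigamma} is the mean squared distance from $g$ to $\tau K(\zeta_1)$, so $\E|g-F|^2=\delta$. Equation~\eqref{FOC} says that $\E\bar F(g-F)=0$. Hence $\E|F|^2=\E\bar Fg=1-\delta$. It follows that the equivariant function
\[
u_*(h,\zeta):=\frac{F(h,\zeta)-(1-\delta)h}{\sqrt{\delta(1-\delta)}}
\]
has second moment one and is uncorrelated with $g$.

Let $g,g'$ be standard Gaussians with correlation $\rho\in[0,1]$, and put $\Phi(\rho):=\E u_*(g,\zeta_1)\overline{u_*(g',\zeta_1)}$. By the Hermite expansion, $\Phi$ is a power series with non-negative coefficients, and $\Phi(1)=1$. Also $\Phi(0)>0$, because $F=\tau\zeta_1$ when $\zeta_1\ne0$. Let $F':=F(g',\zeta_1)$. A projection onto a convex set satisfies $|F-F'|^2\le\ip{F-F'}{g-g'}$, and the right side has mean $2(1-\rho)(1-\delta)$. Therefore
\[
2\delta(1-\delta)(1-\Phi(\rho))=\E|F-F'|^2-2(1-\delta)^2(1-\rho)\le2\delta(1-\delta)(1-\rho),
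\]
so that $\Phi(\rho)\ge\rho$. If equality held at some $\rho_0<1$, convexity would force equality on $[\rho_0,1]$. It would then hold everywhere, contradicting $\Phi(0)>0$. Thus the iterates $\Phi^{\circ T}(0)$ increase to $1$.

Fix a small $\eta''>0$, and choose $T$ with $\Phi^{\circ T}(0)>1-\eta''$. Let $u$ be the normalized $L^2$ projection of $u_*$ onto the polynomials in $(g,\zeta_1)$ and their conjugates of degree at most $D$. This projection preserves equivariance and orthogonality to $g$. As $D\to\infty$, we have $u\to u_*$ in $L^2$, and the covariance function $\Phi_u$ of $u$ converges uniformly to $\Phi$. For large $D$, the polynomial $u$ thus satisfies the hypotheses of Lemma~\ref{LemSE}, together with $\E|u-u_*|^2<\eta''$ and $\Phi_u^{\circ T}(0)>1-\eta''$.

Set $h:=h^T$. Property (ii) follows from Lemma~\ref{LemSE}. The correlation of $H^T$ and $H^{T+1}$ is $\Phi_u^{\circ T}(0)$. Write $u_*$ for the vector $u_*(h,\zeta)$. With probability tending to one,
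\[
\|h-Mu_*\|_2\le\|h^T-h^{T+1}\|_2+\|M\|\,\|u^T-u_*\|_2\le C\sqrt{\eta''p}.
\]
By~\eqref{Mprops}, we have $PM=(1-\delta_p)M+\sqrt{\delta_p(1-\delta_p)}\,I$. Hence
\[
Ph=(1-\delta_p)h+\sqrt{\delta_p(1-\delta_p)}\,u_*+\big(P-(1-\delta_p)I\big)(h-Mu_*).
\]
The first two terms add up to $F(h,\zeta)$, up to an error of norm $o(\sqrt p)$. Taking $\eta''$ small enough gives property (i). \qed

\section{Proof of Lemma~\ref{LemPair}}\label{AppPair}

Write $X=X_{i\theta}$, $X'=X_{j\theta'}$ and $T=\log p$, so that $\Lambda\le T/2$ for large $p$. By~\eqref{Bsquare}, the correlation $\rho:=\E XX'$ satisfies $|\rho|\le2|B_{ij}|$.

Let $\alpha,\alpha'\in\C$ have modulus at most $T$. Then $\alpha X+\alpha'X'=\sum_kY_k$, where the $Y_k$ are independent and symmetric, and
\[
|Y_k|\le CT(|B_{ik}|+|B_{jk}|)\,|z_k|/\kappa=o(1).
\]
Hence $\log\E e^{Y_k}=\frac12\E Y_k^2+O(\E|Y_k|^4)$. By~\eqref{CondB}, we have $\sum_k\E|Y_k|^4\le CT^4\eps p/(\kappa^4n^2)=CT^4/\bar s$. Since $T^2\mu\to0$ and $T^4/\bar s\to0$, we obtain
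\begin{equation}\label{mgf}
\E e^{\alpha X+\alpha'X'}=e^{(\alpha^2+\alpha'^2)/2}\Big(1+\rho\alpha\alpha'+O\big(T^4(\rho^2+1/\bar s)\big)\Big).
\end{equation}

Taking $\alpha=\Lambda$ and $\alpha'=0$ gives $\E\varphi(X)\le C$. By~\eqref{Choices}, we have $\sup\varphi\le CL^{1-c}$. These two facts prove the first claim.

For the second claim, write $\chi(t)=\int e^{\alpha t}\,\pi(d\alpha)$, where $\pi$ is a complex measure made of three parts:
\[
\varphi(t)=\frac{\sqrt{1+a}}\Lambda e^{-\Lambda^2/2}\,\E\big[e^{-\mathrm i\Omega\Lambda}e^{(\Lambda+\mathrm i\Omega)t}\big],\qquad
t=\frac1{2\pi\mathrm i}\oint_{|\alpha|=1}\frac{e^{\alpha t}}{\alpha^2}\,d\alpha,\qquad
\frac1\Lambda=\frac{e^{0\cdot t}}\Lambda,
\]
with $\Omega\sim N(0,a)$. The weighted measure $e^{(\re\alpha)^2/2}|\pi|(d\alpha)$ has total mass at most $C$. Its mass on $\{|\alpha|>T\}$ is at most $C\,\Prob[|\Omega|>T/2]\le C/p$.

Now integrate~\eqref{mgf} against $\pi\otimes\pi$. Both the left side and the main term $e^{(\alpha^2+\alpha'^2)/2}(1+\rho\alpha\alpha')$ are bounded by $Ce^{((\re\alpha)^2+(\re\alpha')^2)/2}$ on the whole support. For the left side, this follows from~\eqref{mgf} at the real parts. For the main term, it follows from $\rho\Lambda^2\to0$. So the region where $|\alpha|>T$ or $|\alpha'|>T$ contributes $O(1/p)$. The full integral of the main term is
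\[
(\E\chi(Z))^2+\rho\,(\E Z\chi(Z))^2=0,
\]
and the error term contributes $O(T^4(\rho^2+1/\bar s))$. \qed

\section{Proof of Corollary~\ref{CorFourier}}\label{AppFourier}

Condition~\eqref{CondA} is immediate. Suppose that $|U_{kj}|\le K/\sqrt p$, and put $Z_k:=p\,U_{kj}\,U^*e_k$. The entries of $Z_k$ are at most $K^2$ in modulus. Its mean over a uniform index $k$ is $e_j$, and $Be_j$ is the average of $Z_k-e_j$ over the sampled rows. Hoeffding's inequality gives $\mu\le C\sqrt{(\log p)/n}$ with probability $1-O(p^{-2})$, and then $\mu(\log p)^2\to0$ by~\eqref{CondC}.

Fix $q\ge2$. Moments of $\|Be_j\|_q$ can only increase if the rows are sampled with replacement (see~\cite[Theorem~4]{Hoe}, and~\cite{GN} for vector-valued sums). In that model, $\E\|Be_j\|_q\le C_qp^{1/q}/\sqrt n$ and $\|Z_k-e_j\|_q\le2K^2p^{1/q}$. For $x$ in the unit ball of the dual of $\ell_q$, we also have $\E|x^*Z_k|^2\le K^2\|Ux\|_2^2\le K^2$. The moment form of Talagrand's inequality for empirical processes~\cite[Chapter~12]{BLMbook} therefore gives
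\[
\big(\E\|Be_j\|_q^m\big)^{1/m}\le C_q\Big(\frac{p^{1/q}}{\sqrt n}+\sqrt{\frac mn}+\frac{m\,p^{1/q}}n\Big).
\]
Take $m=3\log p$. Markov's inequality and a union bound show that $\max_j\|Be_j\|_q\le C_qp^{1/q}/\sqrt n$ with probability at least $1-p^{-2}$. Along any sequence with strictly increasing $p$, the Borel--Cantelli lemma shows that~\eqref{CondB} holds almost surely, first for integer $q$ and hence for all $q$. The corollary follows by applying Theorem~\ref{ThmMain} conditionally on $A$. \qed

\end{document}
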